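# The Palis finiteness conjecture in the $C^1$ topology for partially hyperbolic diffeomorphisms with one-dimensional centers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider partially hyperbolic diffeomorphisms whose center has a dominated splitting into lines. We prove that on a $C^1$-open and dense set of them, every $C^2$ diffeomorphism has finitely many ergodic SRB measures, all hyperbolic, whose basins cover Lebesgue almost every point. It follows that any diffeomorphism of a closed manifold can be $C^1$-approximated by one with a homoclinic tangency, by one with infinitely many sinks, or by a smooth one with finitely many physical measures attracting almost every point.

## 1. Introduction

Let $M$ be a closed manifold. The *basin* $B(\mu)$ of an invariant measure is the set of points whose empirical measures $\frac1n\sum_{s<n}\delta_{f^sx}$ converge to $\mu$. The measure is *physical* if its basin has positive volume. Palis [Pa] conjectured that every diffeomorphism can be approximated by one with finitely many physical measures whose basins cover almost all of $M$.

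A compact set $Q$ is *filtrating* for $f$ if $Q=U_1\setminus\operatorname{int}U_2$, where the $U_l$ are compact and $f(U_l)\subset\operatorname{int}U_l$. Examples are $Q=M$ and trapping regions. Put $\Lambda_f=\bigcap_{n\in\mathbb Z}f^n(Q)$. Let $\mathrm{PH}_k(Q)$ be the open set of $f\in\operatorname{Diff}^1(M)$ for which $Q$ is filtrating and there is a dominated splitting
$$T_{\Lambda_f}M=E^u\oplus E_1\oplus\dots\oplus E_k\oplus E^s,\qquad \dim E_i=1,\tag{1}$$
with $E^u\ne0$ uniformly expanded and $E^s$ uniformly contracted.

**Theorem A.** There is a $C^1$-open and dense set $\mathcal O\subset\mathrm{PH}_k(Q)$ such that every $C^2$ diffeomorphism $g\in\mathcal O$ has the following properties.

1. There are finitely many ergodic SRB measures in $Q$. They are all hyperbolic, hence physical, and their number is locally bounded on $\mathcal O$.
2. Lebesgue almost every point whose forward orbit stays in $Q$ lies in one of their basins.
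3. If $k=1$, every ergodic Gibbs $u$-state in $Q$ has nonzero center exponent.

Moreover, every $f\in\mathcal O$ has finitely many quasi-attractors in $Q$.

A quasi-attractor is a chain class with arbitrarily small trapping neighborhoods.

**Theorem B.** Let $\mathcal N\subset\operatorname{Diff}^1(M)$ be the closure of the set of diffeomorphisms with a homoclinic tangency or infinitely many sinks. On an open and dense subset of $\operatorname{Diff}^1(M)\setminus\mathcal N$, every $C^2$ diffeomorphism has finitely many physical measures. Each is a sink or a hyperbolic SRB measure, and their basins cover almost all of $M$.

Crovisier, Pujals and Sambarino have announced that, generically far from tangencies, the extremal bundles are nontrivial and there are finitely many sinks; see [Cr2, §4.2]. Granting that result, Theorem B gives the finiteness conjecture in the whole complement of the closure of tangencies. We do not use the announcement. We do not prove $C^r$-density for $r>1$, nor the stochastic stability that Palis also conjectured.

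### Previous results

*Density of finiteness and basin covering.* This was known on surfaces far from tangencies (Pujals–Sambarino [PS]). It was also known, in the $C^r$ topology, for partially hyperbolic skew products with circle fibers (Viana–Yang [VY]). Tsujii [Ts] treated partially hyperbolic surface endomorphisms.

*Weaker conclusions in general settings.* Cao–Mi–Yang [CMY] proved that, far from tangencies, one can approximate by an essentially Morse–Smale system or by one having some SRB measure. That measure need not be hyperbolic or physical. Crovisier–Pujals [CP] obtained finitely many hyperbolic attractors with dense union of basins, generically far from both tangencies and heterodimensional cycles. Crovisier–Potrie–Sambarino [CPS] proved that finiteness of quasi-attractors is $C^1$-open and dense when $k=1$.

*Conditional results.* Finiteness and basin covering are known when the relevant measures are *assumed* to have no zero exponents [BV, ABV, HYY, CYZ, MC]. The strongest results for (1) are due to Burguet [Bu], who assumes that the ergodic SRB measures are hyperbolic, and to Cao–Mi [CM], who also allow higher-dimensional sign-definite bundles. See [COSY] for a criterion without domination inside the center.

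Theorem A shows that the absence of zero exponents, in the form these results need for SRB measures, holds on an open and dense set. It allows any dimension and any $k$. It assumes no center foliation, accessibility or invariant volume.

### Method

We start from the idea of Mi and Cao [MC]. If an empirical limit of a Lebesgue typical point has a component with contracting center, a density argument places the point in a basin. Otherwise the center exponent is positive, and the entropy inequality of [CCE] upgrades the limit to a Gibbs state of a larger bundle. We make this dichotomy stable under perturbation and use it as the step of an induction over the center lines.

Each step requires removing zero exponents. Following Shub–Wilkinson [SW] (see also [BB, ACW]), we borrow expansion from a stronger bundle. A perturbation of size $\varepsilon$ gains only about $\varepsilon^2$, and without an invariant volume it may move the Gibbs states by much more. Our main new tool, Proposition 6, is a single realization of a random field at a tiny spatial scale. It keeps the gain for *all* relevant Gibbs states while they converge to states of the unperturbed map.

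## 2. Setting and standard facts

It suffices to show that every small neighborhood $\mathcal U$ of any $f_0\in\mathrm{PH}_k(Q)$ contains a nonempty open set on which Theorem A holds.

For $g\in\mathcal U$ we have $\Lambda_g\subset\operatorname{int}Q$. An orbit that leaves $Q$ never returns, and every chain class meeting $Q$ lies in $\Lambda_g$. By Conley theory, $\Lambda_g$ and each chain class have arbitrarily small filtrating neighborhoods. These persist under $C^0$-small perturbations, so we may shrink $Q$.

Put $F_i=E^u\oplus E_1\oplus\dots\oplus E_i$ and $d_i=\dim F_i$ for $0\le i\le k$. Let $G_i$ be the sum of the remaining bundles. Use an adapted metric [Go] in which the bundles are nearly orthogonal. On a neighborhood of $Q$ fix narrow closed cone fields $\mathcal C_i$ around $F_i$, strictly invariant under every $g\in\mathcal U$, and similar cones around $G_i$ for the inverses. Vectors in $\mathcal C_0$ are expanded by at least some $\beta>1$.

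Write $\mathbf m$ for the conorm and $S_n$ for Birkhoff sums. Let
$$\phi_0^g=\log\mathbf m(Dg|E^u),\qquad \phi_i^g=\log\|Dg|E_i\|,\qquad \phi^g_{k+1}=\log\|Dg|E^s\|.$$
If $E^s=0$, let $\phi_{k+1}^g$ be a large negative constant. For some $\gamma_0>0$, uniformly on $\mathcal U$,
$$\mathbf m(Dg^n|F_i)\ge C^{-1}e^{S_n\phi_i^g},\qquad \|Dg^n|G_i\|\le Ce^{S_n\phi^g_{i+1}},\qquad \phi^g_{i+1}\le\phi^g_i-\gamma_0.\tag{2}$$

Invariant measures are probabilities on $\Lambda_g$, and we use the Wasserstein distance. Let $\lambda_i(x)$ be the Birkhoff average of $\phi_i^g$, and put
$$\lambda_i(g,\mu)=\int\phi_i^g\,d\mu,\qquad J_i(g,\mu)=\int\log|\det Dg|F_i|\,d\mu.$$
Both are continuous in $(g,\mu)$. An ergodic measure or periodic orbit has *level $i$* if $\lambda_i>0>\lambda_{i+1}$.

**(F1) Unstable disks** [ABC, §8]. For almost every $x$ with $\lambda_i(x)>0$, with respect to any invariant measure,
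$$W^i(x)=\Big\{y:\limsup_n\tfrac1n\log d(g^{-n}x,g^{-n}y)<-\max(0,\lambda_{i+1}(x))\Big\}$$
is an injectively immersed $C^1$ manifold tangent to $F_i(x)$.

The graph transform gives the following uniform version. Fix $f\in\mathcal U$ and $c>0$. Extend the splitting of $f$ continuously near $\Lambda_f$, and extend $\phi=\phi_i^f$ continuously to $M$. Define
$$\Gamma_L(g)=\Big\{x\in\Lambda_g:\sum_{s=1}^m\phi(g^{-s}x)\ge\frac{cm}2-L\ \text{ for all }m\ge1\Big\}.$$
There is a $C^1$-neighborhood $\mathcal V(f,c)$ of $f$, on which $|\phi_i^g-\phi|\le c/8$, with the following property. For $r$ small in terms of $L$, each $x\in\Gamma_L(g)$ has a disk $W_r^i(g,x)$ tangent to $\mathcal C_i$. It is a graph over the $r$-ball of $F_i^f(x)$, and $g^{-m}$ contracts it by $C_Le^{-cm/4}$. Almost surely it is a neighborhood of $x$ in $W^i(x)$.

By domination, it is the only graph through $x$ whose backward iterates remain small with all chords in $\mathcal C_i$. Consequently, if $g_n\in\mathcal V(f,c)$ converges to $f$ *uniformly* and $x_n\in\Gamma_L(g_n)$ converges to $x$, then $x\in\Gamma_L(f)$ and the disks converge uniformly.

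**(F2) Gibbs states** [LY], [BRW, Theorem 7.2]. Let $g$ be $C^2$ and let $\mu$ be ergodic with $\lambda_i>0$. There is a measurable partition $\xi$ subordinate to $W^i$ such that $g^{-n}\xi$ increases to the partition into points. One has
$$H_\mu(g^{-1}\xi\mid\xi)\le J_i(g,\mu),$$
with equality exactly when the conditional measures on $W^i$ are absolutely continuous. We then call $\mu$ a *Gibbs $i$-state*. In that case the conditionals are equivalent to leaf volume. The ratio of their densities at $y$ and $x$ is $\prod_{s\ge1}\operatorname{Jac}(g^{-s}x)/\operatorname{Jac}(g^{-s}y)$, where $\operatorname{Jac}$ is the leafwise Jacobian.

Gibbs $0$-states are the ergodic Gibbs $u$-states. An ergodic SRB measure is a Gibbs $i$-state with $\lambda_{i+1}\le0$.

**(F3) Periodic orbits.** An ergodic measure of level $i$ is *related* to a periodic orbit $p$ of level $i$ if, for almost every $x$, $W^u(x)$ meets $W^s(p)$ and $W^s(x)$ meets $W^u(p)$. These intersections lie in $\Lambda_g$, so they are transverse.

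Every ergodic measure of level $i$ is related to a periodic orbit in its chain class, even if $g$ is only $C^1$ [Cr1, Proposition 1.4 and its proof]. For $C^1$-generic $g$, periodic orbits of equal index in one chain class are homoclinically related [BC, ABCDW].

With the notation of (F1), call $n$ an *$L$-time* of $x$ if $\sum_{s=1}^m\phi(f^{n-s}x)\ge cm/2-L$ for $1\le m\le n$.

**Lemma 1.** Let $\mu$ be $f$-invariant with $\lambda_i\ge c$ almost everywhere, and let $\varepsilon>0$. There is $L$ such that:

(a) if $g_n\to f$ uniformly and $g_n$-invariant measures $\nu_n$ converge to $\mu$, then $\nu_n(\Gamma_L(g_n))>1-\varepsilon$ for large $n$;

(b) if the empirical measures of $x$ converge to $\mu$ along $N_n$, then for large $n$ at least $(1-\varepsilon)N_n$ integers up to $N_n$ are $L$-times.

*Proof.* Choose $\ell$ so that $\psi=(3c/4-S_\ell\phi/\ell)^+$ has $\mu$-integral less than $c\varepsilon/8$. The same bound holds for $(g_n,\nu_n)$ when $n$ is large. By the maximal inequality, outside a set of measure $\varepsilon/2$ all backward averages of $\psi$ are at most $c/4$. There the backward sums of $S_\ell\phi/\ell$ of length $m$ are at least $cm/2$. They differ from those of $\phi$ by at most $L=2\ell\|\phi\|_\infty$. For (b), use the maximal inequality for finite sequences. ∎

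## 3. A closed entropy condition

We need a substitute for Gibbs $i$-states that makes sense for $C^1$ maps and is closed under limits. For $i=0$, compare [Ya, CYZ, HYY].

Fix a small $r_0$. An *$i$-set* is a compact $X\subset Q$ of diameter at most $r_0$ with $\exp_x^{-1}y\in\mathcal C_i(x)$ for all $x,y\in X$. It is a Lipschitz graph over a subset of $F_i$, so its $d_i$-dimensional volume is uniformly bounded. An *$i$-disk* is a $C^1$ disk of dimension $d_i$ near $Q$ satisfying the same diameter and chord conditions.

By strict invariance of the cones, there is $r_1>0$ such that $g(X)\cap Q$ is an $i$-set whenever $g\in\mathcal U$ and $X$ is an $i$-set of diameter less than $r_1$. A finite partition $\alpha$ is *small* if its atoms have diameter less than $r_1$. Write $\alpha^n=\bigvee_{s<n}g^{-s}\alpha$.

The probabilities supported on $i$-sets form a compact space. A *decomposition* of $\mu$ is a probability $\tau$ on this space with $\int\sigma\,d\tau(\sigma)=\mu$. Define
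$$a_n(\mu,\alpha)=\sup_\tau\int H_\sigma(\alpha^n)\,d\tau(\sigma),\qquad h_i(\mu,\alpha)=\inf_n\frac{a_n(\mu,\alpha)}n,$$
$$\mathcal G_i(g)=\{\mu\text{ invariant}:\ h_i(\mu,\alpha)\ge J_i(g,\mu)\text{ for every small }\alpha\}.$$

We record three properties.

*Averaging.* Choose $\sigma$ with law $\tau$, choose $A\in\alpha$ with probability $\sigma(A)$, and form $g_*\sigma(\cdot\mid A)$. This gives a new decomposition $\Theta\tau$ of $\mu$. The chain rule says
$$\int H_\sigma(\alpha^n)\,d\tau=\sum_{s<n}\int H_\sigma(\alpha)\,d\Theta^s\tau.$$
So $a_n$ is subadditive. As in Misiurewicz's proof of the variational principle, $\bar\tau=\frac1n\sum_{s<n}\Theta^s\tau$ satisfies
$$\int H_\sigma(\alpha^m)\,d\bar\tau=\frac mn\int H_\sigma(\alpha^n)\,d\tau+O(m^2/n).\tag{3}$$

*Continuity.* Suppose $\tau_n\to\tau$, $g_n\to g$ uniformly, and the barycenter $\mu$ of $\tau$ is $g$-invariant with $\mu(\partial\alpha)=0$. Then $\sigma(\partial\alpha^m)=0$ for $\tau$-almost every $\sigma$, so
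$$\int H_\sigma(\alpha^m_{g_n})\,d\tau_n\to\int H_\sigma(\alpha^m_g)\,d\tau.\tag{4}$$
By compactness, $a_m$ and $h_i$ are upper semicontinuous at such $(g,\mu)$.

*Test partitions.* Conditional entropy is concave in the measure, so
$$a_n(\mu,\alpha')\le a_n(\mu,\alpha)+nH_\mu(\alpha'\mid\alpha).$$
To prove $\mu\in\mathcal G_i(g)$, it therefore suffices to test small partitions in the algebra generated by any one countable basis of the topology. In particular, partitions with null boundary suffice.

**Lemma 2.**

(a) Each $\mathcal G_i(g)$ is convex, and $\{(g,\mu):\mu\in\mathcal G_i(g)\}$ is closed.

(b) Given $f\in\mathcal U$ and $t>0$, there are $a>0$, $N_0$ and a $C^1$-neighborhood $\mathcal W$ of $f$ with the following property. Let $D$ be an $i$-disk, $N\ge N_0$, and $f_1,\dots,f_N\in\mathcal W$. Consider the points $x_0\in D$ whose orbit $x_s=f_s(x_{s-1})$ stays in $Q$ for $s\le N$ and has empirical measure at distance at least $t$ from $\mathcal G_i(f)$. These points have volume at most $e^{-aN}$.

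(c) If $\mu\in\mathcal G_i(g)$ and $\lambda_i>0$ almost everywhere, then almost every ergodic component of $\mu$ lies in $\mathcal G_i(g)$.

(d) Let $g$ be $C^2$ and let $\mu$ be ergodic with $\lambda_i>0$. Then $\mu\in\mathcal G_i(g)$ if and only if $\mu$ is a Gibbs $i$-state. In that case $\mu\in\mathcal G_l(g)$ for all $l\le i$.

*Proof.* (a) The function $a_n$ is concave in $\mu$. Closedness follows from (4).

(b) Suppose the claim fails. Cover the measures at distance at least $t$ from $\mathcal G_i(f)$ by finitely many closed balls disjoint from it. We obtain $N_n\to\infty$, sequences of maps tending to $f$, and subsets $B_n$ of $i$-disks of volume $e^{-o(N_n)}$, whose empirical measures all lie in one of these balls.

Let $\sigma_n$ be normalized volume on $B_n$. Along a subsequence, the averages of its first $N_n$ images converge to an $f$-invariant measure $\mu$. The ball is convex, so $\mu\notin\mathcal G_i(f)$.

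Take a small $\alpha$ with $\mu(\partial\alpha)=0$. Let $\alpha_n$ be the partition by itineraries of length $N_n$, and $\operatorname{Jac}_n$ the Jacobian along the disk at time $N_n$. For each atom $A$, the final image of $A\cap B_n$ lies in an $i$-set. Hence $\int_A\operatorname{Jac}_n\,d\sigma_n\le C/\operatorname{vol}B_n$. Jensen's inequality on each atom gives
$$H_{\sigma_n}(\alpha_n)\ge\int\log\operatorname{Jac}_n\,d\sigma_n-o(N_n)=N_nJ_i(f,\mu)-o(N_n).$$
The equality holds because, away from the two ends of the segment, the points are close to $\Lambda_f$ and the tangent planes are close to $F_i$.

Statements (3) and (4) hold equally for sequences of maps tending to $f$. Applied to the Dirac mass at $\sigma_n$, they give a decomposition $\tau$ of $\mu$ with $\int H_\sigma(\alpha^m)\,d\tau\ge mJ_i(f,\mu)$ for all $m$. Thus $\mu\in\mathcal G_i(f)$, a contradiction.

(c) We first prove a Ruelle inequality: $h_i(\nu,\alpha)\le J_i(g,\nu)$ for ergodic $\nu$ with $\lambda_i>0$.

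Fix $m$. Take a partition $\eta$ of diameter at most $s$ such that each $s$-ball meets boundedly many atoms. Let $X\subset\Lambda_g$ be an $i$-set inside one atom, and let $x\in X$. For small $s$, the set $g^mX$ is an $i$-set. Its projection to $F_i(g^mx)$ lies within $s$ of the image of a $Cs$-ball under $Dg^m|F_i(x)$. So it meets at most
$$N_m(x)=C\max_{0\le l\le d_i}\|\wedge^lDg^m|F_i(x)\|$$
atoms, with $C$ independent of $m$ and $s$. The chain rule gives
$$a_{nm}(\nu,\alpha)\le\log\#\eta+n\int\log N_m\,d\nu+nH_\nu(\alpha^m\mid\eta).$$
Divide by $nm$ and let $n\to\infty$, then $s\to0$, then $m\to\infty$. This proves the inequality.

Now let $\mu_x$ be the ergodic components of $\mu$, and assume $\mu(\partial\alpha)=0$. Splitting $M$ into $q$ invariant sets writes $\mu=\sum t_l\mu_l$, and
$$a_n(\mu,\alpha)\le\log q+\sum t_l\,a_n(\mu_l,\alpha).$$
Hence $h_i(\mu,\alpha)\le\sum t_lh_i(\mu_l,\alpha)$. Refine these splittings so that their conditional measures converge almost surely to $\mu_x$. Upper semicontinuity and Fatou's lemma give
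$$J_i(g,\mu)\le h_i(\mu,\alpha)\le\int h_i(\mu_x,\alpha)\,d\mu\le\int J_i(g,\mu_x)\,d\mu=J_i(g,\mu).$$
So $h_i(\mu_x,\alpha)=J_i(g,\mu_x)$ almost surely. Apply this to the countably many test partitions generated by a basis with $\mu$-null boundaries.

(d) Suppose $\mu$ is a Gibbs $i$-state. Then $B(\mu)$ has positive volume in a small unstable disk. By Fubini it has positive volume in some $l$-disk for each $l\le i$. Part (b) and Borel–Cantelli give $\mu\in\mathcal G_l(g)$.

Conversely, let $\mu\in\mathcal G_i(g)$, and take $\alpha$ with null boundary and very small diameter. Average almost optimal decompositions for $a_n$ as in (3), and pass to a limit $\tau$. Then
$$\int H_\sigma(\alpha^m)\,d\tau\ge mJ_i(g,\mu)\quad\text{for all }m.$$
For $\tau$-almost every $\sigma$ and all $s\ge1$, the set $g^{-s}(\operatorname{supp}\sigma)$ is an $i$-set of diameter at most $\operatorname{diam}\alpha$. Indeed this is a closed condition, and it holds after $s$ or more applications of $\Theta$.

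Fix $0<\gamma<\lambda_i-\max(0,\lambda_{i+1})$. By (2), if $\ell$ is large and $\alpha$ is fine enough, $g^\ell$ stretches each chord of these sets based at $z$ by at least $\exp(S_\ell\phi^g_i(z)-\gamma\ell)$. Therefore almost every $\sigma$ lies in a single leaf $W^i$. It is then carried by countably many atoms of the partition $\xi$ of (F2).

Given $\varepsilon>0$, choose $q$ so that, on average over $\sigma$, the $q$ heaviest atoms carry mass at least $1-\varepsilon$. Conditioning on which of them, if any, contains the point gives
$$\int H_\sigma(\alpha^m)\,d\tau\le\log(q+1)+\varepsilon m\log\#\alpha+H_\mu(\alpha^m\mid\xi).$$
Also, for every $s$,
$$H_\mu(\alpha^m\mid\xi)\le(m+s)H_\mu(g^{-1}\xi\mid\xi)+mH_\mu(\alpha\mid g^{-s}\xi).$$
Divide by $m$ and let $m\to\infty$, $s\to\infty$, $\varepsilon\to0$. We get $J_i(g,\mu)\le H_\mu(g^{-1}\xi\mid\xi)$, and (F2) applies. ∎

## 4. Traps

We use periodic orbits to follow SRB measures under perturbation, as in the skeletons of [DVY]. For a periodic orbit $p$ of level $i$, define the invariant set
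$$A_p(g)=\{x:\lambda_i(x)>0,\ W^i(x)\cap W^s(p)\ne\emptyset\}.$$
An invariant measure is *$p$-free* if it gives $A_p(g)$ measure zero. For a set $\mathcal T$ of orbits, *$\mathcal T$-free* means $p$-free for every $p\in\mathcal T$. We use the same letter for $p$ and its continuations.

Iterating an intersection point backward and using Poincaré recurrence gives:

**(R)** If $X\subset\Gamma_L(f)$ and $\mu(X\cap A_p(f))>0$, then for every small $r$ some $x\in X$ has $W^i_r(f,x)\cap W^s(p)\neq\emptyset$.

**Lemma 3.** Let $\mu$ be $f$-invariant with $\lambda_i\ge c$ almost everywhere. Let $g_n\in\mathcal V(f,c)$ converge uniformly to $f$. Assume that on some fixed neighborhood of $p$ the maps $g_n$ are sufficiently $C^1$-close to $f$, the required closeness depending only on $f$ and $p$. If $g_n$-invariant measures $\nu_n$ converge to $\mu$, then
$$\liminf\nu_n(A_p(g_n))\ge\mu(A_p(f)).$$

*Proof.* Suppose not, and pass to a subsequence realizing the lower limit. Let $X_n$ be a subset of $\Gamma_L(g_n)\setminus A_p(g_n)$ of full relative measure on which (F1) applies. Let $X\subset\Gamma_L(f)$ be a Hausdorff limit of the closures. Along the corresponding subsequence, $\mu(X)\ge\limsup\nu_n(X_n)$. By Lemma 1, $\mu(X\cap A_p(f))>0$ if $L$ is large.

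By (R) there are $x\in X$ and $y\in W^i_{r/2}(f,x)\cap W^s(p)$. The orbit of $y$ lies in $\Lambda_f$. The local stable manifolds of $p$ for $g_n$ have uniform size and converge uniformly to that for $f$. So a small disk around $y$ in $W^s(p)$ is a uniform limit of disks in the stable manifolds for $g_n$, tangent to the cone around $G_i$.

Take $x_n\in X_n$ tending to $x$. By (F1) and transversality of the cones, those disks meet $W^i_r(g_n,x_n)$ for large $n$. This contradicts $x_n\notin A_p(g_n)$. ∎

The same lemma holds for the inverse maps, with $G_i$ in place of $F_i$.

For a $C^2$ map $g$, call $p$ a *trap* if it is related to an ergodic SRB measure $m_p$ of the same level.

**Lemma 4.** Let $p$ be a trap of level $i$.

(a) Let $D_n$ be $i$-disks with uniformly Hölder tangent planes. If they converge in $C^1$ to a disk whose interior meets $W^s(p)$ transversely, then $\liminf\operatorname{vol}(D_n\cap B(m_p))>0$.

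(b) A Gibbs $i$-state that is not $p$-free equals $m_p$.

*Proof.* Take an $m_p$-typical point whose stable manifold crosses $W^u(p)$. Iterate it forward until the crossing lies in its local stable disk and the point is a leafwise density point of the intersection of a Pesin block with $B(m_p)$. The nearby local stable disks through that set lie in $B(m_p)$, cross $W^u(p)$, and form a family of positive transverse measure.

By the inclination lemma, a fixed iterate of the limit disk crosses a positive-measure compact subfamily. So does the same iterate of $D_n$ for large $n$. Stable holonomies on a Pesin block have uniformly bounded Jacobians [BP, §8.6], which proves (a).

For (b), let $\nu$ be such a state. By (F2), almost every point of a typical leaf $W^i(x)$ lies in $B(\nu)$. By (a), a subset of positive volume lies in $B(m_p)$. ∎

The next lemma is the density argument of [MC] for a nonuniformly expanding bundle. For attracting sets, compare [CM, Theorem B].

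**Lemma 5.** Let $p$ be a trap of level $i$ for $g$, and let $c>0$. Consider the points whose forward orbit stays in $Q$ and has an empirical limit $\mu$ which is not $p$-free and satisfies $\lambda_i\ge c$ almost everywhere. Lebesgue almost all of them lie in $B(m_p)$.

*Proof.* Suppose not. After iterating forward and applying Fubini, we find a smooth $i$-disk $D$ containing a positive-volume set $Z$ of exceptions whose forward orbits stay very near $\Lambda_g$.

Use (F1) with $f=g$. If $n$ is a large $L$-time of an interior point $x\in Z$, then $g^nD$ contains the ball $\Delta_n(x)$ of some radius $r=r(L)$ around $g^nx$. For $m\le n$, the map $g^{-m}$ contracts this ball by $C_Le^{-cm/4}$. Its tangent planes are uniformly Hölder, and the distortion of $g^{-n}$ on it is bounded in terms of $L$. These are the estimates of [ABV, §2] with an extra constant. Let $\Delta_n'(x)$ be the concentric ball of radius $r'=r/(1+2C_L)$.

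Fix $x\in Z$ and its limit $\mu$. Let $X_L\subset\Gamma_L(g)$ be the set of accumulation points of $g^nx$ along $L$-times. By Lemma 1(b), $\mu(X_L\cap A_p(g))>0$ for some $L$. By (R) and the uniqueness in (F1), a subsequence of the $\Delta_n'(x)$ converges to a disk whose interior crosses $W^s(p)$. By Lemma 4, there is $b>0$ such that $B(m_p)$ fills a fraction at least $b$ of $\Delta_n'(x)$ for infinitely many $L$-times.

Reduce $Z$ to a compact set of positive volume with common $L$ and $b$. Let $O\supset Z$ be open in $D$. For each $x\in Z$ choose such a time $n(x)$ so large that $V(x)=g^{-n(x)}\Delta_{n(x)}(x)$ lies in $O$. Define $V'(x)$ from $\Delta'$ in the same way.

From a finite cover of $Z$ by sets $V'(x)$, select a disjoint subfamily greedily, in order of increasing $n(x)$. If $V'(y)$ meets $V'(x)$ and $n(y)\ge n(x)$, backward contraction gives $V'(y)\subset V(x)$. So the selected sets $V(x)$ cover $Z$. By bounded distortion,
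$$\operatorname{vol}Z\le\sum\operatorname{vol}V(x)\le C\sum\operatorname{vol}\big(V'(x)\cap B(m_p)\big)\le C\operatorname{vol}(O\setminus Z),$$
with $C$ independent of $O$. This is a contradiction. ∎

## 5. Raising an exponent of all Gibbs states

**Proposition 6.** Let $f\in\mathcal U$, $0\le j<k$ and $c>0$. There are $\varepsilon_0,c_0,C_0>0$ such that, for every smooth $\chi:M\to[0,\varepsilon_0]$, there are $C^\infty$ diffeomorphisms $g_n\in\mathcal V(f,c)$ with the following properties.

(a) $g_n\to f$ uniformly, and $\|Dg_n(x)-Df(x)\|\le C_0\chi(x)+o(1)$ uniformly in $x$.

(b) Let $0\le i\le k$. Suppose that, along a subsequence, Gibbs $i$-states $\nu_n$ of $g_n$ converge to a measure $\mu$ with $\lambda_i\ge c$ almost everywhere for $f$. Then $\mu\in\mathcal G_i(f)$ and
$$\liminf\lambda_{j+1}(g_n,\nu_n)\ge\lambda_{j+1}(f,\mu)+c_0\int\chi^2\,d\mu.$$

In the proof, $F_l$ and $G_l$ are the continuously extended bundles of $f$.

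### Step 1. A random diffeomorphism

Take a Poisson process of unit intensity in $\mathbb R^d$, $d=\dim M$, with independent fair signs $s_z$. Keep the points $z$ having no other point within distance $2$. Put
$$\theta(y)=\sum_{z\text{ kept}}s_z\varphi(y-z),$$
where $\varphi\neq0$ is a smooth radial function supported in the open unit ball.

All derivatives of $\theta$ have deterministic bounds. Its germ at $y$ depends only on the process in $B(y,3)$. The law of $(\theta(y),d\theta(y))$ is symmetric and does not depend on $y$. Finally, $\mathbb E[(d\theta(y)w)^2]=v|w|^2$ for a constant $v>0$.

At $x\in\Lambda_f$ choose nonzero $e\in F_j(x)$ and $e'\in E_{j+1}(x)$. The vectors $e$ and $e+e'$ are independent, so some chart $\kappa$ satisfies $|D\kappa\,e|>|D\kappa(e+e')|$. Extend $e+e'$ to a smooth local vector field and multiply it by a bump function with small support.

For a plane $P$ near $F_l(x)$, let $\Pi_P$ be the projection onto $P$ along $G_l(x)$. By compactness and scaling, we obtain finitely many charts $\kappa_a$ and smooth fields $X_a$ supported in their domains such that
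$$\sum_a\Big(|D\kappa_a\Pi_PX_a|^2-|D\kappa_a\Pi_{P'}X_a|^2\Big)\ge1\tag{5}$$
near $\Lambda_f$, for all $P$ near $F_j$ and $P'$ near $F_{j+1}$.

Let $\omega=(\theta_a)$ be independent copies of $\theta$. For a $C^\infty$ diffeomorphism $\tilde f$ close to $f$ and a small $\delta>0$, define
$$g_\omega(x)=\tilde f\Big(\exp_x\Big(\delta\chi(x)\sum_a\theta_a\big(\kappa_a(x)/\delta\big)X_a(x)\Big)\Big).$$
Then $\|D^sg_\omega\|=O(\delta^{1-s})$ for each $s\geq1$. As $\delta\to0$ and $\tilde f\to f$,
$$Dg_\omega(x)=Df(x)(I+\Xi)+o(1),\qquad \Xi=\chi\sum_aX_a\otimes\zeta_a,$$
where $\zeta_a=d\theta_a(\kappa_a(x)/\delta)\circ D\kappa_a(x)$. This gives $C_0$.

For the rest of the proof, replace the cones by narrower cones around the $F_l$, in which (5) holds. Lemma 2(b) remains valid for these cones and for smaller $Q$, with $\mathcal G_i(f)$ unchanged. Choose the width, and then $\varepsilon_0$, so small that the following hold near $\Lambda_f$:

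- $g_\omega\in\mathcal V(f,c)$ preserves these cones and contracts distances between planes in them. Its invariant bundles lie in the cones of half the width.
- The logarithmic Jacobian of $g_\omega$ on $d_0$-planes in $\mathcal C_0$ at nearby points varies by at most $\frac14\log\beta$.
- On small balls tangent to $\mathcal C_0$, intrinsic distance is at most $\beta^{1/2}$ times ambient distance.

Fix $t>0$, $L$ and $i$. We will shrink $Q$, then choose $\tilde f$, and finally take $\delta$ small. Implied constants are independent of $\delta$ and $\omega$.

### Step 2. Independent marks

The *mark* at $x$ is the list of values of $(\theta_a,d\theta_a)$ at $\kappa_a(x)/\delta$. Entries with $x\notin\operatorname{supp}X_a$ are irrelevant, and we fill them with independent copies. The law of the mark does not depend on $x$.

A point and its mark determine $g_\omega(x)$ and $Dg_\omega(x)$. So a starting point and any sequence of $N$ marks determine a *segment*: points $y_0,\dots,y_N$ and linear maps $A_s:T_{y_s}M\to T_{y_{s+1}}M$.

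Measure volumes on $d_l$-planes in $\mathcal C_l$ by projecting to $F_l$ along $G_l$, declaring the bundles of (1) orthogonal. Let $\operatorname{Jac}_l$ be the volume growth of $F_l(y_0)$ under $A_{N-1}\cdots A_0$. For a segment in $Q$ put
$$Y=\frac1N\log\frac{\operatorname{Jac}_{j+1}}{\operatorname{Jac}_j}-\frac1N\sum_{s<N}\big(\phi^f_{j+1}+c_0\chi^2\big)(y_s),\qquad c_0=\frac v4.$$
Call a segment *$t$-bad* if it stays in $Q$ and either $Y\le-t$ or its empirical measure is at distance at least $t$ from $\mathcal G_i(f)$.

We claim that, for independent marks and every $i$-disk $D$,
$$\int_D\mathbb P(\text{the segment from }y\text{ is }t\text{-bad})\,dy\le e^{-aN}\tag{6}$$
for all large $N$, with $a>0$ independent of $\delta$.

First fix the marks. The points are then moved by maps $x\mapsto\tilde f(\exp_x(\delta\chi\sum_a\xi_aX_a))$ with bounded *constants* $\xi_a$. These maps tend to $\tilde f$ in $C^1$ as $\delta\to0$. So Lemma 2(b) controls the empirical measures.

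Next fix the starting point. Let $P$ be the current image of $F_l(y_0)$; it is independent of the next mark. The next step multiplies its volume by the Jacobian of $Df$ on $F_l$ times $\det(I+\Xi\Pi_P)$. The relative error is arbitrarily small when $Q$, $d_{C^1}(\tilde f,f)$ and $\delta$ are small. Since the $\zeta_a$ are independent and centered,
$$\mathbb E\log\det(I+\Xi\Pi_P)=-\tfrac12\mathbb E\operatorname{tr}\big((\Xi\Pi_P)^2\big)+O(\chi^3)=-\frac{v\chi^2}2\sum_a|D\kappa_a\Pi_PX_a|^2+O(\chi^3).$$
The last error depends only on the charts, fields and cones.

Subtract the case $l=j$ from the case $l=j+1$. By (5), the result is at least $c_0\chi^2$ if $\varepsilon_0$ is small. Thus, until the segment leaves $Q$, $NY$ is a sum of bounded increments with conditional means at least $-t/2$. Azuma's inequality completes the proof of (6).

### Step 3. A small family containing the unstable disks

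Let $\mathcal D$ be the family of maps
$$\psi:[-1,1]^{d_i}\to M,\qquad\psi(u)=\exp_z\big(\delta^2(\iota u+R(u))\big),$$
of the following kind. The point $z$ lies in $Q$. The linear isometry $\iota$ sends $\mathbb R^{d_0}$ and $\mathbb R^{d_i}$ into the half-width cones around $F_0$ and $F_i$. Finally,
$$R(0)=0,\qquad DR(0)=0,\qquad\|D^sR\|\le K_s\delta^{s-1}\quad(s\ge2).$$

The family $\mathcal D$ does not depend on $\omega$. By Taylor's formula, $z$, $\iota$ and the $r$-jet of $R$ at $0$ determine $\psi$ up to $O(\delta^{r+2})$. So for each fixed $r$,
$$\mathcal D\text{ has a uniformly }\delta^r\text{-dense subset of cardinality }\delta^{-O(1)}.\tag{7}$$

We claim that, for suitable constants $K_s$, every $g=g_\omega$ and every $x\in\Gamma_L(g)$, some $\psi\in\mathcal D$ with $z=x$ parametrizes a piece of the unstable disk of $x$.

Fix $0<\gamma<\min(\gamma_0,c/8)$ and a small $\rho>0$. Rescale the exponential chart at $g^{-m}x$ by the factor
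$$\rho_m=\rho\delta\exp\Big(-\sum_{s=1}^m\big(\phi_i^g(g^{-s}x)-\gamma\big)\Big)\le\rho e^L\delta.$$
In these charts the linear parts of $g$ are $e^{\gamma-\phi_i^g}Dg$. By (2), they form a uniformly hyperbolic sequence with unstable spaces $F_i^g$. The derivatives of order $s\ge2$ are $O((\rho e^L)^{s-1})$. For small $\rho$, the Hadamard–Perron theorem gives unstable graphs with each derivative bounded independently of $\delta$, $\omega$ and $x$. Restricting to scale $\delta^2$ proves the claim.

In the same charts, the backward iterates of this piece have diameter $O(\delta e^{-\gamma m/2})$. So the density ratios of (F2) are $1+O(\delta)$ on it.

### Step 4. Close returns are rare

Choose $C_1$ so that marks at points more than $C_1\delta$ apart depend on disjoint balls of the Poisson processes. Put $T=\lceil3\log(1/\delta)/\log\beta\rceil$.

Fix *any* $\omega$ and any $\psi\in\mathcal D$. Let $u$ be uniform in the cube, and write $g=g_\omega$ and $x_s=g^s\psi(u)$. We claim that for small $\delta$, all $n\ge T$, $m<n$ and $y\in M$,
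$$\mathbb P_u\big(x_0,\dots,x_n\in Q,\ d(x_n,y)\le C_1\delta\big)\le\delta^{1/4},\tag{8}$$
and that the same bound holds with $x_m$ in place of $y$.

By Fubini, it suffices to work on a slice $S$ on which only the first $d_0$ coordinates vary. It is tangent to $\mathcal C_0$ and has curvature $O(1/\delta)$. By domination and expansion, its iterates near $Q$ also have curvature $O(1/\delta)$.

Discard the points within $\delta^3$ of $\partial S$; they form a fraction $O(\delta)$. Cover the time-$n$ images of the remaining points that stay in $Q$ by intrinsic balls $W\subset g^nS$ of radius $\delta^{1/2}$, with bounded overlap. These balls exist by the choice of $T$.

The logarithmic distortion of $g^{-n}$ on $W$ is at most
$$\sum_{s\ge1}\min\Big(\tfrac14\log\beta,\ C\delta^{-1/2}\beta^{-s}\Big)\le\tfrac18\log(1/\delta)+O(1).$$

Each of the two events meets $W$ in a set of diameter $O(\delta)$. This is clear for the first. For the second, if $z,z'\in W$ both lie within $C_1\delta$ of their images under $g^{m-n}$, then
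$$d(z,z')\le2C_1\delta+\beta^{-1/2}d(z,z').$$
So each event occupies a fraction $O(\delta^{1/2})$ of $W$, and a fraction $O(\delta^{3/8})$ of $g^{-n}W$. Summing over $W$ proves the claim.

### Step 5. One realization works for all disks

For any $\omega$, the law of $x_T$ on the event $x_0,\dots,x_T\in Q$ is bounded by a sum of volume measures on $i$-disks, with coefficients adding up to at most $\delta^{-C_2}$. To see this, subdivide the cube and use that $g^{\pm T}$ have Lipschitz constants $\delta^{-O(1)}$. Choose
$$N=\lceil C_3\log(1/\delta)\rceil\quad\text{with}\quad\delta^{-C_2}e^{-aN}\le\delta.$$

Let $b_\psi(\omega)$ be the fraction of $u$ for which $x_0,\dots,x_T\in Q$ and the true orbit segment $x_T,\dots,x_{T+N}$ is $t$-bad. We show that for each fixed $q$ and small $\delta$,
$$\mathbb E\,b_\psi^{2q}\le2\cdot4^q\delta^{q/5}.\tag{9}$$

The left side is the probability that $2q$ independent uniform parameters $u_1,\dots,u_{2q}$ all give bad orbits. Follow their orbits one after another, each for $T+N$ steps. At each step reveal the Poisson processes only in the balls that determine the current mark. Given everything revealed so far, the processes outside those balls are still independent Poisson processes.

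Say that an orbit *collides* if, at some time in $[T,T+N)$ before it leaves $Q$, it comes within $C_1\delta$ of a point visited earlier in this procedure. Condition on $\omega,u_1,\dots,u_{l-1}$. By Step 4, orbit $l$ collides with probability at most
$$2q(T+N)^2\delta^{1/4}\le\delta^{1/5}.$$
So at least $q$ orbits collide with probability at most $4^q\delta^{q/5}$.

Attach to each orbit an auxiliary segment starting at its point $x_T$. It uses the true marks before the first collision or exit from $Q$, and fresh independent marks from then on. These marks are independent, with the law of Step 2, conditionally on everything revealed before that orbit's time $T$.

The parameter $u_l$ is independent of $\omega$ and of the earlier orbits. Given the history of those orbits, the law of $x_T$ is therefore an average of the laws described at the start of this step. By (6), the conditional probability that orbit $l$ stays in $Q$ up to time $T$ and has a bad auxiliary segment is at most $\delta$. So this happens for at least $q$ orbits with probability at most $4^q\delta^q$.

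A bad orbit that does not collide agrees with its auxiliary segment. This proves (9).

Since $T+N=O(\log(1/\delta))$, there is a fixed $r$ such that orbits starting $\delta^r$-close remain $\delta^2$-close for $T+N$ steps. Let $\mathcal D_0$ be the corresponding subset in (7). By (9),
$$\mathbb P\big(b_\psi>\delta^{1/20}\big)\le2\cdot4^q\delta^{q/10}.$$
Take $q$ large and then $\delta$ small. A union bound gives an $\omega$ with $b_\psi(\omega)\le\delta^{1/20}$ for all $\psi\in\mathcal D_0$ and all $i$. Fix $g=g_\omega$.

Let $\mathcal B$ be the set of $x\in\Lambda_g$ whose segment $g^Tx,\dots,g^{T+N}x$ is $2t$-bad. Along two $\delta^2$-close orbits, the derivatives of $g$ differ by $O(\delta)$. By contraction in the cones, their values of $Y$ differ by $o(1)$, and so do their empirical measures. Therefore
$$\mathbb P_u(\psi(u)\in\mathcal B)\le\delta^{1/20}\qquad\text{for every }\psi\in\mathcal D.\tag{10}$$

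### Step 6. Conclusion

Let $\nu$ be any Gibbs $i$-state of $g$. Cover $\Gamma_L(g)$ by balls of radius $\delta^2/100$ whose centers are $\delta^2/100$-separated. For each ball, take the disks of Step 3 through its points of $\Gamma_L(g)$, and cut them down to graphs over a common ball of radius $\delta^2/10$.

The resulting plaques are equal or disjoint, and each occupies a definite fraction of a member of $\mathcal D$. By Step 3, the conditionals of $\nu$ on them are comparable to normalized volume. The laminated sets obtained from the different balls have bounded overlap. So (10) gives, for small $\delta$,
$$\nu(\Gamma_L(g)\cap\mathcal B)=O(\delta^{1/20})\le t.$$

Define $g_n$ by this construction with $t=1/n$, $L=n$, $\tilde f\to f$, $\delta\to0$ and $N\to\infty$. Then (a) holds.

Under the hypothesis of (b), Lemma 1 gives $\nu_n(\mathcal B)\to0$. By invariance, $\nu_n$ is the average of the empirical measures of these segments. Since $\mathcal G_i(f)$ is closed and convex, $\mu\in\mathcal G_i(f)$. Finally, $Y$ is uniformly bounded, so $\liminf\int Y\,d\nu_n\ge0$. On the other hand,
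$$\int Y\,d\nu_n=\lambda_{j+1}(g_n,\nu_n)-\int\big(\phi^f_{j+1}+c_0\chi^2\big)\,d\nu_n+O(1/N).$$
This proves (b). ∎

## 6. Induction over the center lines

Suppose that finite sets $\mathcal T_i$ of periodic orbits of level $i$ are given, with continuations over an open set $\mathcal U'\subset\mathcal U$. Define
$$\mathcal K_0(g)=\mathcal G_0(g),\qquad\mathcal F_i(g)=\{\mu\in\mathcal K_i(g):\mu\text{ is }\mathcal T_i\text{-free}\},\qquad\mathcal K_{i+1}(g)=\mathcal F_i(g)\cap\mathcal G_{i+1}(g).$$

For $0\le j\le k+1$, say that $\mathcal U'$ has *depth $j$* if there are $\mathcal T_0,\dots,\mathcal T_{j-1}$ and $0<c\le\log\beta$ such that, for all $i<j$:

- every $p\in\mathcal T_i$ is a trap for every $C^2$ map $g\in\mathcal U'$;
- $\lambda_{i+1}(g,\mu)\ge c$ for all $g\in\mathcal U'$ and $\mu\in\mathcal F_i(g)$.

For $i=k$, the second condition means $\mathcal F_k(g)=\emptyset$. The set $\mathcal U$ has depth $0$.

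At depth $j$, the following holds for each $i\le j$.

**(K)** The family $\mathcal K_i$ has closed graph over $\mathcal U'$. Each $\mu\in\mathcal K_i(g)$ has $\lambda_i\ge c$ almost everywhere, and almost all its ergodic components lie in $\mathcal K_i(g)$.

For $i=0$ this is Lemma 2(a),(c). Suppose it holds for some $i<j$. Then $\mathcal F_i$ has closed graph by Lemma 3, and it contains almost all components of its elements. So its elements have $\lambda_{i+1}\ge c$ almost everywhere. Lemma 2(a),(c) now gives (K) for $i+1$.

**Proposition 7.** A nonempty open set $\mathcal U'$ of depth $j\le k$ contains a nonempty open set of depth $j+1$.

*Proof.* The compact set $\mathcal K_j(g)$ varies upper semicontinuously, so it varies continuously on a residual set. Choose a continuity point $f\in\mathcal U'$ that also has the generic property in (F3).

*A robust trap in each relevant class.* Let $\Omega\subset Q$ be a chain class of $f$. Suppose it carries an ergodic $\mu\in\mathcal K_j(f)$ with $\lambda_{j+1}<0$. This measure has level $j$. It has positive entropy, so $G_j\ne0$ by Ruelle's inequality. Choose $p\subset\Omega$ related to $\mu$, and put $\mathcal T(\Omega)=\{p\}$. If there is no such measure, put $\mathcal T(\Omega)=\emptyset$.

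In the first case, $p$ is a trap for every $C^2$ map near $f$. Indeed, let $f_n\to f$ in $C^1$, with $f_n$ of class $C^2$. By continuity there are $\nu_n\in\mathcal K_j(f_n)$ converging to $\mu$. Apply Lemma 3 to the maps and to their inverses. For large $n$, a positive-measure set of components of $\nu_n$ have level $j$ and are related to $p$. By (K) and Lemma 2(d), they are SRB measures.

Say this holds on the $C^1$-ball of radius $3\varepsilon$ around $f$. The property localizes:

**(L)** Let $U$ be any neighborhood of $\Omega$. Then $p$ is a trap for every $C^2$ map $g\in\mathcal U$ that is $\varepsilon$-close to $f$ in $C^1$ on $U$ and sufficiently $C^0$-close to $f$ on $M$.

To prove (L), interpolate between $g$ and a smooth approximation of $f$, using a fixed bump function supported in $U$. If the $C^0$ distance is small, this gives a $C^2$ map $\tilde g$ in the $3\varepsilon$-ball that equals $g$ on a filtrating neighborhood of $\Omega$. The measure $m_p$ for $\tilde g$, and the orbits relating it to $p$, lie in the chain class of $p$. They therefore lie in that neighborhood, and serve for $g$ as well.

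*The remaining measures.* If $\mathcal T(\Omega)=\{p\}$, then by (F3) and the inclination lemma no ergodic measure of level $j$ on $\Omega$ is $p$-free. So in both cases, by (K),
$$\lambda_{j+1}(f,\mu)\ge0\quad\text{for every }\mathcal T(\Omega)\text{-free }\mu\in\mathcal K_j(f)\text{ supported on }\Omega.\tag{11}$$
By Lemma 3, the $\mathcal T(\Omega)$-free elements of $\mathcal K_j(f)$ form a compact set.

*The case $j=k$.* By (11), no such measure is supported on $\Omega$. By compactness, none is supported in some filtrating neighborhood of $\Omega$. Finitely many of these neighborhoods cover the chain recurrent set in $Q$. Let $\mathcal T_k$ be the union of the corresponding sets $\mathcal T(\Omega)$. Then $\mathcal F_k(f)=\emptyset$. Since $\mathcal F_k$ has closed graph, it is empty near $f$.

*The case $j<k$.* Take $\varepsilon_0,c_0,C_0$ from Proposition 6. Reduce $\varepsilon_0$ so that the maps $2C_0\varepsilon_0$-close to $f$ lie in $\mathcal U'$ and satisfy the closeness hypothesis of Lemma 3 for the old traps. For each class $\Omega$ choose $0<\varepsilon_\Omega\le\varepsilon_0$ so that $2C_0\varepsilon_\Omega$ is small enough for (L) and for Lemma 3 at $\mathcal T(\Omega)$.

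By (11) and compactness, $\Omega$ has a filtrating neighborhood such that every $\mathcal T(\Omega)$-free $\mu\in\mathcal K_j(f)$ supported in it satisfies
$$\lambda_{j+1}(f,\mu)>-c_0\varepsilon_\Omega^2.$$
These neighborhoods meet the chain recurrent set in invariant sets that are relatively open and closed. Take a finite subcover, belonging to distinct classes $\Omega_1,\dots,\Omega_m$. Refine it to a partition of the chain recurrent set in $Q$ into compact invariant sets $R_l\supset\Omega_l$, with $R_l$ inside the neighborhood of $\Omega_l$.

Let $\mathcal T_j=\bigcup_l\mathcal T(\Omega_l)$. Choose a smooth $\chi:M\to[0,\varepsilon_0]$ equal to $\varepsilon_{\Omega_l}$ near $R_l$. By ergodic decomposition,
$$\lambda_{j+1}(f,\mu)+c_0\int\chi^2\,d\mu>0\qquad\text{for all }\mu\in\mathcal F_j(f).\tag{12}$$

Let $g_n$ be given by Proposition 6. For large $n$ it lies in $\mathcal U'$. By (L), the orbits in $\mathcal T_j$ are traps for all $C^2$ maps in a neighborhood of $g_n$.

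We claim that $\lambda_{j+1}>0$ on $\mathcal F_j(g_n)$ for large $n$. Otherwise, along a subsequence, there are ergodic $\nu_n\in\mathcal F_j(g_n)$ with $\lambda_{j+1}(g_n,\nu_n)\le0$, converging to some $\mu$. By Lemma 2(d), they are Gibbs $i$-states for all $i\le j$.

We show by induction that $\mu\in\mathcal F_i(f)$ for $i=0,\dots,j$. At stage $i$ we know that $\lambda_i\ge c$ holds $\mu$-almost everywhere: this is automatic for $i=0$, and otherwise follows from $\mu\in\mathcal F_{i-1}(f)$. Proposition 6 gives $\mu\in\mathcal G_i(f)$, and Lemma 3 shows that $\mu$ is $\mathcal T_i$-free. So $\mu\in\mathcal F_i(f)$.

Now (12) and Proposition 6 give $\liminf\lambda_{j+1}(g_n,\nu_n)>0$. This contradiction proves the claim.

Fix a large $n$. The family $\mathcal F_j$ has closed graph near $g_n$, so $\lambda_{j+1}$ has a positive lower bound on $\mathcal F_j(g)$ for all $g$ in a neighborhood of $g_n$. After decreasing $c$, this neighborhood has depth $j+1$. ∎

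## 7. Proofs of the theorems

**Proof of Theorem A.** By Proposition 7, $\mathcal U$ contains a nonempty open set $\mathcal U'$ of depth $k+1$. Let $\mathcal T=\bigcup_i\mathcal T_i$, and let $g\in\mathcal U'$ be $C^2$.

(1) Let $\nu$ be an ergodic SRB measure in $Q$. It is a Gibbs $j$-state with $\lambda_{j+1}\le0$ for some $j$, so $\nu\notin\mathcal F_j(g)$. By Lemma 2(d), it lies in $\mathcal G_i(g)$ for all $i\le j$. Hence $\nu\in\mathcal K_i(g)\setminus\mathcal F_i(g)$ for some $i\le j$. By Lemmas 2(d) and 4(b), $\nu=m_p$ for some $p\in\mathcal T_i$. Thus there are at most $\#\mathcal T$ ergodic SRB measures, all hyperbolic.

(2) By Lemma 2(b), Borel–Cantelli and Fubini, for almost every $x$ whose forward orbit stays in $Q$, every empirical limit $\mu$ lies in $\bigcap_i\mathcal G_i(g)$. Since $\mathcal F_k(g)=\emptyset$, we have $\mu\in\mathcal K_i(g)\setminus\mathcal F_i(g)$ for some $i$. By (K) and Lemma 5, almost every such $x$ lies in $B(m_p)$ for some $p\in\mathcal T$.

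(3) An ergodic Gibbs $u$-state either lies in $\mathcal F_0(g)$ and has $\lambda_1\ge c$, or equals some $m_p$ of level $0$ and has $\lambda_1<0$.

Finally, suppose $f\in\mathcal U'$ has $m$ quasi-attractors in $Q$. They have disjoint trapping neighborhoods in $Q$, which persist for a nearby smooth map. By (2), each contains the support of an ergodic SRB measure of that map. So $m\le\#\mathcal T$. ∎

**Proof of Theorem B.** Outside $\mathcal N$, the number of hyperbolic sinks is finite and lower semicontinuous. By Baire's theorem it is locally constant on an open dense subset. Take a generic $f$ in that subset. By Crovisier–Sambarino–Yang [CSY], every chain class $\Omega$ of $f$ has a splitting (1), where $E^u$ may be trivial.

Suppose $E^u=0$ and $\Omega$ is not a sink, so that $k\ge1$. If an ergodic measure on $\Omega$ had $\lambda_1\le0$, the ergodic closing lemma [Ma] and Franks' lemma would create a new sink near $\Omega$ by an arbitrarily small perturbation. This contradicts local constancy. So all invariant measures on $\Omega$ have $\lambda_1>0$. Hence $E_1$ is uniformly expanded and can serve as $E^u$.

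Every class other than a sink therefore has a filtrating neighborhood $Q$ with $f\in\mathrm{PH}_k(Q)$ for some $k$. Finitely many of these, together with the basins of the sinks, cover the chain recurrent set of every $g$ near $f$. Every forward orbit of $g$ converges to a sink or eventually stays in one of these sets.

Intersect the finitely many open dense sets given by Theorem A near $f$. For a $C^2$ map in the intersection, finitely many sinks and hyperbolic SRB measures attract almost every point. In particular, there are no other physical measures. ∎
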